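\documentclass[12pt]{amsproc}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}

\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bz}{\mathbf z}
\newcommand{\ba}{\mathbf a}
\newcommand{\XX}{\mathfrak X}

\begin{document}

\title[Closed verbal subgroups]{The words with closed verbal subgroups in finitely generated profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E18; 20F12; 20E10; 20F24.}
\keywords{Verbal subgroups, width, profinite groups, conjugacy classes.}

\begin{abstract}
Let $w$ be a nontrivial element of a free group $F$. We prove that the verbal subgroup $w(G)$ is closed in every finitely generated profinite group $G$ if and only if $w\notin F''(F')^p$ for every prime $p$. Equivalently, these are exactly the words whose width in a finite group is bounded in terms of the number of generators. This settles a problem of Nikolov and Segal, and it yields a BFC-theorem for all such words in finitely generated residually finite groups. For a multilinear commutator $w$, whose width may be infinite, we show in an arbitrary group $G$ that if $|x^{w(G)}|\le m$ for every $w$-value $x$, then $w(G)'$ has finite order bounded in terms of $m$ and $w$.
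\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be a group-word and $G$ a group. We denote by $G_w$ the set of values of $w$ in $G$ and by $w(G)$ the subgroup that they generate. No closure is taken when $G$ is profinite. The word $w$ has \emph{width} at most $f$ in $G$ if every element of $w(G)$ is a product of at most $f$ elements of $G_w\cup G_w^{-1}$.

A bound on the width is the most direct way of passing from $G_w$ to $w(G)$. For instance, B. H. Neumann's BFC-theorem \cite{bhn} bounds $|G'|$ in terms of the largest size of a conjugacy class of $G$. Hence, if $w$ has width at most $f$ and $|x^{w(G)}|\le m$ for all $x\in G_w$, then $|w(G)'|$ is $(f,m)$-bounded, that is, finite and bounded by a function of $f$ and $m$. The BFC-theorems of Dierings and Shumyatsky \cite{dieshu} and of Detomi, Morigi and Shumyatsky \cite{dms} are delicate because no such $f$ is available there. This leads to the question of which words have bounded width.

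The question is best known for finite groups with a given number of generators. By a standard compactness argument, a word has bounded width in the finite continuous images of a profinite group $G$ if and only if $w(G)$ is closed (see \cite{words}). Roman'kov \cite{rom} found a finitely generated pro-$p$ group in which $G''$ is not closed. The two main general results are the following, due to Nikolov and Segal \cite{ns1,ns2} and to Jaikin-Zapirain \cite{jaikin}, respectively.

\begin{theorem}\label{known}
Let $w$ be a nontrivial element of a free group $F$.
\begin{enumerate}
\item If $w\notin F'$ or $w=[x_1,\dots,x_n]$, then $w(G)$ is closed in every finitely generated profinite group $G$.
\item The subgroup $w(G)$ is closed in every finitely generated pro-$p$ group $G$ if and only if $w\notin F''(F')^p$.
\end{enumerate}
\end{theorem}

Following Segal, we call $w$ a \emph{J-word} if $w\notin F''(F')^p$ for every prime $p$. By (2), a nontrivial word whose verbal subgroup is closed in all finitely generated profinite groups is a J-word. Whether the converse holds is asked in \cite{ns2} and in \cite[Question 13 and the subsequent discussion]{nik}, and is discussed at length in \cite[Chapter 4]{words}. Segal \cite{words} proved it for profinite groups that are soluble. Our main result is that it holds in general.

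\begin{theorem}\label{main}
For a nontrivial word $w$ the following are equivalent.
\begin{enumerate}
\item $w$ is a J-word.
\item $w(G)$ is closed in every finitely generated profinite group $G$.
\item For every $d$, the width of $w$ in finite $d$-generator groups is $(d,w)$-bounded.
\end{enumerate}
\end{theorem}

Thus the property depends only on the image of $w$ in the free metabelian group. It holds, for example, for $[x,y]z$ with an arbitrary $z\in F''$. We deduce Theorem \ref{main} from a statement about abstract quotients of profinite groups, in which finite generation is not assumed.

\begin{theorem}\label{quot}
Let $w$ be a J-word, $G$ a profinite group and $N$ a normal subgroup of $G$, not necessarily closed, such that $G/N$ satisfies the law $w$. Then every finitely generated subgroup of $G/N$ is virtually nilpotent.
\end{theorem}

For closed $N$ this follows from a theorem of Burns and Medvedev \cite{bm}. For arbitrary groups satisfying $w$ the conclusion fails, as the infinite Burnside groups show.

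Returning to conjugacy classes, we obtain a BFC-theorem for all J-words.

\begin{corollary}\label{bfcJ}
Let $w$ be a J-word and $G$ a $d$-generator residually finite group such that $|x^{w(G)}|\le m$ for all $x\in G_w$. Then $|w(G)'|$ is $(d,m,w)$-bounded.
\end{corollary}

Multilinear commutators (words obtained by nesting commutators, with no repeated variable) need not be J-words. For them, under the same hypothesis on conjugacy classes, it was shown in \cite{dms} that $[w(w(G)),w(G)]$ has bounded order. The finiteness of $w(G)'$ was left undecided in \cite{dieshu,dms}, even for $w=[x,y]$. In the last section we prove it by a separate, elementary argument.

\begin{theorem}\label{bfc}
Let $w$ be a multilinear commutator in $n$ variables and $G$ any group such that $|x^{w(G)}|\le m$ for all $x\in G_w$. Then $|w(G)'|$ is $(m,n)$-bounded.
\end{theorem}

The proof of Theorem \ref{quot} is a perturbation argument. Given a tuple $\bg$ in $G$, we must show that certain words $r(\bg)$ lie in $N$. We construct a second tuple $\bh$ such that a large finite set of the elements $r(\bh)$ generates a pronilpotent subgroup. The law $w$ then forces these elements into $N$. At the same time we arrange that each $h_i^{-1}g_i$ is a finite product of $w$-values, conjugates of the $r(\bh)$, and their inverses. So $\bg$ and $\bh$ agree modulo $N$. For this last point we apply the theorems of Nikolov and Segal \cite{ns3} to an auxiliary subgroup of $G$. A related use of such theorems, to show that finitely generated perfect groups are not approximable by finite soluble groups, is due to Nikolov, Schneider and Thom \cite{nst}. The proof depends on the classification of finite simple groups and on Zelmanov's solution of the restricted Burnside problem \cite{ze}. It gives no explicit bound for the width.

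\section{Preliminary results}

In Sections 2--4 we fix a J-word $w$. Being a J-word means that $w$ is not a law of $C_p\wr\mathbb Z$ for any prime $p$. By Groves \cite{groves}, finitely generated metabelian groups satisfying such a law are virtually nilpotent. So the theorem of Burns and Medvedev \cite{bm} applies to $w$.

\begin{theorem}\label{BM}
There are positive integers $c$ and $e$, depending only on $w$, with the following property. If $\Gamma$ is a soluble or residually finite group satisfying $w$, then $\Gamma^e$ is nilpotent of class at most $c$. If $\Gamma$ is also finitely generated, then it is virtually nilpotent.
\end{theorem}

\begin{lemma}\label{u}
There are an integer $k\ge1$ and a consequence $u(x,y)$ of the law $w$ that is a word in $x,x^y,\dots,x^{y^k}$ and has exponent sum $1$ in one of these letters, say $x^{y^{j_0}}$.
\end{lemma}

\begin{proof}
Let $\Gamma=\langle x\rangle\wr\langle y\rangle\cong\mathbb Z\wr\mathbb Z$. Since $\Gamma/w(\Gamma)$ is virtually nilpotent, $w(\Gamma)$ contains a commutator $[x,y^a,\dots,y^a]$ with $a\ge1$ and $n\ge1$ entries $y^a$. Let $u$ be a preimage of it in $w(F_2)$, where $F_2$ is free on $x,y$. Then $u$ is a word in the letters $x^{y^j}$, and its exponent sums are the coefficients of the polynomial $(t^a-1)^n$. Conjugating by a power of $y$ makes all the indices $j$ nonnegative.
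\end{proof}

We keep $c,e,k,u,j_0$ fixed. By \cite{ze}, the locally nilpotent groups of exponent dividing $e$ form a variety $\mathfrak L$. Let $\XX$ be the variety of extensions of nilpotent groups of class at most $c$ by groups in $\mathfrak L$. It contains all finite nilpotent groups satisfying $w$.

The next lemma is essentially the known pronilpotent case of Theorem \ref{main} (see \cite{jaikin,words}). We recall how it follows from the pro-$p$ case by successive approximation.

\begin{lemma}\label{pronil}
If $P$ is a finitely generated pronilpotent group, then $P/w(P)\in\XX$.
\end{lemma}

\begin{proof}
We may treat separately the Sylow subgroups for the primes dividing $e$ and the product of the remaining ones. If $P$ is a pro-$p$ group, then $P/w(P)$ is a pro-$p$ group by Theorem \ref{known}(2), and so it lies in $\XX$.

Suppose now that the order of $P$ is prime to $e$. We show that $\gamma_{c+1}(P)\le w(P)$. Let $F$ be free on $x_0,\dots,x_c$. Theorem \ref{BM}, applied to $F/w(F)\gamma_{c+2}(F)$, gives $v\in w(F)$ with
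\[v\equiv[x_0,\dots,x_c]^{e^{c+1}}\pmod{\gamma_{c+2}(F)}.\]
Let $\ba$ range over the $c$-tuples from a finite generating set of $P$, and consider the product $\prod_{\ba}v(z_{\ba},\ba)$ in a finite continuous image $H$ of $P$. Replace each $z_{\ba}$ by $z_{\ba}t_{\ba}$, where $t_{\ba}\in\gamma_j(H)$. Modulo $\gamma_{j+c+1}(H)$ this multiplies the product by $\prod_{\ba}[t_{\ba},\ba]^{e^{c+1}}$, which can be any element of $\gamma_{j+c}(H)/\gamma_{j+c+1}(H)$. Taking $j=1,2,\dots$ in turn, we see that the product assumes every value in $\gamma_{c+1}(H)$. By compactness it assumes every value in $\gamma_{c+1}(P)$.
\end{proof}

\begin{lemma}\label{ext}
Let $\Gamma$ be a finitely generated group satisfying $w$. If $\Gamma$ has a normal subgroup $R\in\XX$ such that $\Gamma/R$ is virtually nilpotent, then $\Gamma$ is virtually nilpotent.
\end{lemma}

\begin{proof}
By Theorem \ref{BM} it suffices to show that $\Gamma$ is virtually soluble. The $\mathfrak L$-verbal subgroup of $R$ is nilpotent. Factoring it out, we may assume that $R\in\mathfrak L$. It is now enough to show that $R$ is finitely generated, for then $R$ is finite.

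We claim that $\langle x^{\langle y\rangle}\rangle$ is finite for all $x\in R$ and $y\in\Gamma$. We may assume that $x$ is a $p$-element. Then $P_n=\langle x,x^y,\dots,x^{y^n}\rangle$ is a finite $p$-group. For $n\ge k$, the relations $u(x,y)^{y^i}=1$ with $0\le i\le n-k$ give $n-k+1$ independent linear relations among its $n+1$ generators modulo the Frattini subgroup. So $P_n$ can be generated by $k$ elements. By \cite{ze} its order is bounded independently of $n$, and the claim follows.

We finish with a variant of the argument of Milnor and Rosset \cite{rosset}. Take a subnormal series from $\Gamma$ down to $R$ with finite or infinite cyclic factors. We show that finite generation passes from each term $\Delta$ to the next term $\Delta_1$. This is clear for a finite factor, so let $\Delta=\langle y\rangle\ltimes\Delta_1$. As $\Delta_1/R$ is finitely generated, there is a finitely generated $H\le\Delta_1$ with $\Delta=\langle y,H\rangle$ and $\Delta_1=HR$. Then $\Delta_1=\langle H^{\langle y\rangle}\rangle$. Choose a finite set $Z\subseteq R$ such that $\langle H,Z\rangle$ contains $H^y$ and $H^{y^{-1}}$. The subgroup $\langle H,Z^{\langle y\rangle}\rangle$ is normalized by $y$, so it equals $\Delta_1$. By the claim it is finitely generated.
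\end{proof}

\begin{lemma}\label{finiteX}
Let $F$ be a free group of finite rank and $R$ a normal subgroup such that $F/R$ is virtually nilpotent. There is a finite set $X\subseteq R$ with the following property: if $\Gamma$ is a quotient of $F$ satisfying $w$, and the image of $\langle X\rangle$ in $\Gamma$ lies in $\XX$, then $\Gamma$ is virtually nilpotent.
\end{lemma}

\begin{proof}
Write $\XX(H)$ for the $\XX$-verbal subgroup of $H$, and put $V=w(F)\XX(R)$. By Lemma \ref{ext}, the group $F/V$ is virtually nilpotent, hence finitely presented. So $V$ is the normal closure of finitely many elements. They lie in $w(F)\XX(\langle X\rangle)$ for some finite $X\subseteq R$. Any $\Gamma$ as in the statement is then a quotient of $F/V$.
\end{proof}

We use the following consequences of the classification. A nonabelian finite simple group is $2$-generated and has soluble outer automorphism group, of derived length at most $3$. A finite almost simple group is $3$-generated \cite{dl}. Only finitely many nonabelian finite simple groups satisfy $w$ \cite{jones}, and in the others $w$ has bounded width \cite{ls}.

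For a profinite group $A$, let $A_0$ be the intersection of the open normal subgroups with almost simple quotient. Thus $A_0=A$ if $A$ is soluble. The following statements are contained in \cite[Theorems 1.5, 1.6 and 1.9]{ns3}.

\begin{theorem}\label{NS}
Let $A$ be a finitely generated profinite group and $Y$ a finite subset.
\begin{enumerate}
\item If $A=A_0\overline{\langle Y\rangle}=\overline{A'\langle Y\rangle}$, then finitely many conjugates of elements of $Y$ generate $A$ topologically.
\item If $Y=Y^{-1}$ generates $A$ topologically and $H$ is a closed normal subgroup, then $[H,A]$ is closed and is generated abstractly by the commutators $[h,y]$ with $h\in H$ and $y\in Y$.
\item For every $n\ge1$, the subgroup $A^n$ generated abstractly by the $n$th powers is open.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{dense}
Let $A$ be a finitely generated profinite group and $N$ a dense normal subgroup containing $w(A)$. If $A'\langle Y\rangle$ is dense for some finite set $Y\subseteq N$, then $A'\le N$.
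\end{lemma}

\begin{proof}
The group $A/A_0$ is a subdirect product of almost simple groups. Let $L/A_0$ consist of the elements that project into every socle. Then $A/L$ is soluble. Hence $L/A_0$ projects onto every socle, and so it is a Cartesian product of nonabelian simple groups, each normal in $A/A_0$.

We claim that $L\le NA_0$. By \cite{ls}, the Cartesian product of the factors that do not satisfy $w$ lies in $w(L/A_0)$. The other factors have bounded order, so their centralizers are distinct open subgroups of bounded index. Hence there are only finitely many of them. Such a factor $S$ is not centralized by the dense subgroup $N$, and so $S=[S,N]\le NA_0/A_0$. This proves the claim.

Apply Theorem \ref{NS}(1) to $A/L$. After adding finitely many conjugates to $Y$ we have $A=L\overline{\langle Y\rangle}$. By the claim, adding one element of $N$ for each topological generator of $A$ makes $A=A_0\overline{\langle Y\rangle}$. By Theorem \ref{NS}(1), a finite subset of $N$ now generates $A$ topologically. Theorem \ref{NS}(2) gives $A'\le N$.
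\end{proof}

\section{Lifting through chief factors}

In this section $G$ is a finite group, and a bar denotes images modulo a normal subgroup $M$. We write $g=g_pg_{p'}$ for the decomposition of an element into its commuting $p$-part and $p'$-part.

Let $F$ be free on $x_1,\dots,x_d$ and let $X$ be a finite subset of $F$. Fix an upper bound $\ell$ for the lengths of its elements, and put
\[X^*=\{r^f\mid r\in X,\ f\in F\text{ of length at most }\ell\}.\]
For a tuple $\bh=(h_1,\dots,h_d)$ in $G$ and a prime $p$, set
\[U(\bh)=\langle r(\bh)\mid r\in X\rangle,\qquad Q_p(\bh)=\langle r(\bh)_{p'}\mid r\in X^*\rangle.\]
Both constructions commute with homomorphisms. We call $\bh$ \emph{admissible} if $U(\bh)$ is nilpotent and $Q_p(\bh)$ is a $p'$-group for every prime $p$. The second condition is what allows the first one to be lifted.

\begin{lemma}\label{lift}
Let $M$ be an abelian normal $p$-subgroup of $G$ and $\bar\bh$ an admissible tuple in $G/M$. There are a lift $\bh$ and a $p'$-subgroup $Q$ such that, for all $m_1,\dots,m_d\in C_M(Q)$, the tuple $\bh'=(h_1m_1,\dots,h_dm_d)$ is admissible and $Q_p(\bh')=Q$.
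\end{lemma}

\begin{proof}
Put $\bar Q=Q_p(\bar\bh)$. By the Schur--Zassenhaus theorem, $M$ has a complement $Q$ in the preimage of $\bar Q$. Let $\lambda:\bar Q\to Q$ be the inverse of the projection, and put $D_i=\bar Q\cap\bar h_i\bar Q\bar h_i^{-1}$. For any lift $h_i$, the subgroups $\lambda(D_i)^{h_i}$ and $\lambda(D_i^{\bar h_i})$ are complements to $M$ in the same group, so they are conjugate under $M$. Hence we can choose $h_i$ so that
\begin{equation}\label{conj}
\lambda(a)^{h_i}=\lambda(a^{\bar h_i})\qquad\text{for all }a\in D_i.
\end{equation}
This property is preserved when $h_i$ is multiplied by an element of $C_M(Q)$. So it suffices to prove that every lift $\bh$ satisfying (\ref{conj}) is admissible and has $Q_p(\bh)=Q$.

For $r\in X^*$ put $\lambda_r=\lambda(r(\bar\bh)_{p'})$. If $r$ and $r^{x_i}$ both lie in $X^*$, then $r(\bar\bh)_{p'}\in D_i$, and so $\lambda_r^{h_i}=\lambda_{r^{x_i}}$. By induction on the length of $f$ we get
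\begin{equation}\label{move}
\lambda_r^{f(\bh)}=\lambda_{r^f}\qquad\text{for $r\in X$ and $f$ of length at most $\ell$.}
\end{equation}

Let $r,s\in X$. By (\ref{move}), the element $\lambda_r^{s(\bh)}$ lies in $Q$, and so does $\lambda_r^{\lambda_s}$. These two elements have the same image in $G/M$, because $U(\bar\bh)$ is nilpotent. Hence they are equal. Thus $t_s=s(\bh)\lambda_s^{-1}$ centralizes $\langle\lambda_r\mid r\in X\rangle$. The latter is a nilpotent $p'$-group, as it embeds in $U(\bar\bh)\cap\bar Q$. Since $\bar t_s=s(\bar\bh)_p$, the elements $t_s$ generate a $p$-group. It follows that $U(\bh)$ is nilpotent and that $s(\bh)_{p'}=\lambda_s$ for $s\in X$.

By (\ref{move}), the last equality holds for all $s\in X^*$. Therefore $Q_p(\bh)=Q$. For a prime $q\ne p$, the group $Q_q(\bh)$ is an extension of a $p$-group by $Q_q(\bar\bh)$, so it is a $q'$-group.
\end{proof}

\begin{corollary}\label{liftall}
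For any normal subgroup $M$, every admissible tuple in $G/M$ has an admissible lift.
\end{corollary}

\begin{proof}
Replace $G$ by a minimal supplement $H$ to $M$. Then $H\cap M$ lies in the Frattini subgroup of $H$, so it is nilpotent. Apply Lemma \ref{lift} repeatedly along a chief series of $H$ through $H\cap M$.
\end{proof}

The next lemma controls intersections with nonabelian chief factors.

\begin{lemma}\label{five}
Let $M=\prod_{\omega\in\Omega}S_\omega$ be a minimal normal subgroup of $G$, where each $S_\omega$ is isomorphic to a nonabelian simple group $S$. Let $\bar A\le G/M$ and $\bar s_1,\dots,\bar s_5\in\bar A$. There are lifts $s_1,\dots,s_5$ such that every subgroup $H$ containing them has the following properties.
\begin{enumerate}
\item $H\cap M$ is a direct product, possibly empty, of copies of $S$.
\item Suppose that $\bar H=\bar A$ and that a simple factor $D$ of $H\cap M$ is normal in $H$. If $D$ projects nontrivially to $S_\omega$, then $\bar A$ fixes $\omega$.
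\end{enumerate}
\end{lemma}

\begin{proof}
Start with arbitrary lifts. Let $O$ be an orbit of $\langle s_1,s_2,s_3\rangle$ on $\Omega$. For $\alpha\in O$ and $i\le3$, draw an edge from $\alpha$ to $\alpha s_i$, labelled by the isomorphism $S_\alpha\to S_{\alpha s_i}$ induced by $s_i$. Multiplying $s_i$ on the left by an element of $S_\alpha$ changes this label by an arbitrary inner automorphism and changes no other label.

Fix $\omega\in O$ and a spanning tree. Each of the $2|O|+1\ge3$ edges outside the tree determines a loop at $\omega$, hence an automorphism of $S_\omega$ induced by an element of $\langle s_1,s_2,s_3\rangle$. These automorphisms can be varied independently in their cosets modulo $\mathrm{Inn}(S_\omega)$. Together with $\mathrm{Inn}(S_\omega)$ they generate an almost simple group, which is $3$-generated. By Gasch\"utz's lemma on lifting generators \cite{ga}, we can arrange that they generate this group on their own.

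Do this for every orbit $O$. Then $N_H(S_\omega)$ induces all inner automorphisms of $S_\omega$, for every $\omega\in\Omega$. So the projection of $H\cap M$ to $S_\omega$ is trivial or onto. A subdirect product of copies of $S$ is a direct product of copies of $S$, and (1) follows.

Now let $O$ be an orbit of $\bar A$ of size $n>1$, and put $M_O=\prod_{\omega\in O}S_\omega$. Call a subgroup of $M_O$ diagonal if it projects isomorphically onto each factor. There are $|\mathrm{Aut}\,S|^{n-1}$ diagonal subgroups, and each is self-normalizing in $M_O$. As $S$ is $2$-generated, $|\mathrm{Aut}\,S|<|S|^2$. So the number of pairs $(m_4,m_5)\in M_O\times M_O$ for which $s_4m_4$ and $s_5m_5$ normalize a common diagonal subgroup is at most
\[|\mathrm{Aut}\,S|^{n-1}|S|^2<|M_O|^2.\]
Treating the orbits one at a time, we can therefore choose $s_4,s_5$ so that $\langle s_4,s_5\rangle$ normalizes no diagonal subgroup of any such $M_O$. In the situation of (2), let $O$ be the $\bar A$-orbit of $\omega$. The projection of $D$ to $M_O$ is a diagonal subgroup normalized by $H$. Hence $|O|=1$.
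\end{proof}

\section{Proof of the main theorems}

We keep $X$ and $X^*$ as in Section 3. Let $\bg=(g_1,\dots,g_d)$ be a tuple in a finite group $G$ and let $y_1,\dots,y_t\in G$, where $t\ge1$. We consider pairs $(\bh,\bz)$, where $\bh$ is a $d$-tuple in $G$ and $\bz$ is a tuple in $G$ with entries
\[s_1,\dots,s_5\qquad\text{and}\qquad v_{l,\kappa}\quad(1\le l\le t,\ 0\le\kappa\le2k).\]
To such a pair we attach the elements
\[b_i=h_i^{-1}g_i,\qquad a_{l,\kappa}=u(v_{l,\kappa},y_l)\]
and the subgroups
\begin{gather*}
E=\langle\bz\rangle,\qquad B_p=\langle Q_p(\bh),E,b_1,\dots,b_d\rangle,\\
A=\langle r(\bh),\ b_i,\ E^{y_l^j}\mid r\in X^*,\ i\le d,\ l\le t,\ 0\le j\le k\rangle.
\end{gather*}
Note that $B_p\le A$ and $a_{l,\kappa}\in A\cap w(G)$. We call the pair \emph{good} if
\begin{itemize}
\item[(a)] $\bh$ is admissible;
\item[(b)] $E$ is perfect;
\item[(c)] for every prime $p$, the group $B_p$ has no quotient of order $p$;
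\item[(d)] no epimorphism from $A$ onto a nonabelian simple group satisfying $w$ kills all the $a_{l,\kappa}$.
\end{itemize}
The image of a good pair in a quotient of $G$ is good. The essential feature of the following proposition is that the length of the tuples does not grow with the chief length of $G$.

\begin{proposition}\label{good}
Suppose that $G$ has a normal subgroup $K\ge U(\bg)$ with the following property.
\begin{itemize}
\item[$(*)$] If $\prod_{\omega\in\Omega}S_\omega$ is a nonabelian chief factor of $G$ inside $K$ that satisfies $w$, then every $\omega\in\Omega$ lies on a cycle of length greater than $k$ of some $y_l$.
\end{itemize}
Then a good pair exists.
\end{proposition}

\begin{proof}
We use induction on $|K|$. If $K=1$, take $\bh=\bg$ and let all entries of $\bz$ be trivial. Otherwise, let $M\le K$ be a minimal normal subgroup of $G$. By induction there is a good pair $(\bar\bh,\bar\bz)$ in $G/M$, and we lift it. For any lift, the groups $E,B_p,A$ map onto the corresponding groups $\bar E,\bar B_p,\bar A$.

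\medskip
\emph{Case 1: $M$ is an abelian $p$-group.} Choose a lift $\bz$ with $|E|$ minimal. Since $E'$ maps onto $\bar E$, it contains a lift of $\bar\bz$. So $E=E'$, which is (b).

Among the lifts provided by Lemma \ref{lift}, choose $\bh$ with $|B_p|$ minimal. Then (a) holds. Let $O=O^p(B_p)$ be the smallest normal subgroup of $B_p$ with quotient a $p$-group. It contains the perfect group $E$ and the $p'$-group $Q$. Put $M_1=M\cap B_p$. By (c) in $G/M$ we have $B_p=M_1O$. By coprime action $M_1=C_{M_1}(Q)[M_1,Q]$, and $[M_1,Q]\le O$. Hence
\[b_i=m_io_i\qquad\text{with }m_i\in C_M(Q),\ o_i\in O.\]
Replacing $h_i$ by $h_im_i$ leaves $Q$ and $E$ unchanged and replaces $b_i$ by $o_i$. So it replaces $B_p$ by a subgroup of $O$. By minimality $B_p=O$, which is (c) for the prime $p$.

For a prime $q\ne p$, every homomorphism $B_q\to C_q$ kills $B_q\cap M$. Likewise, every epimorphism from $A$ onto a nonabelian simple group kills $A\cap M$. So (d) and the rest of (c) are inherited from $G/M$.

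\medskip
\emph{Case 2: $M=\prod_{\omega\in\Omega}S_\omega$, with $S_\omega\cong S$ nonabelian simple.} Let $\bh$ be any admissible lift, which exists by Corollary \ref{liftall}. Choose $s_1,\dots,s_5$ as in Lemma \ref{five}. Whatever lifts $v_{l,\kappa}$ we take, the groups $E\cap M$ and $B_p\cap M$ are perfect. So (a), (b) and (c) hold.

Let $\Omega_0$ be the set of points of $\Omega$ fixed by $\bar A$. If $S$ does not satisfy $w$, lift the $\bar v_{l,\kappa}$ arbitrarily. If $S$ satisfies $w$, we lift them so that
\begin{equation}\label{act}
\text{for each $\omega\in\Omega_0$, some $a_{l,\kappa}$ acts nontrivially on $S_\omega$.}
\end{equation}
To do this, use $(*)$ to choose, for each $\omega\in\Omega_0$, an index $l=l(\omega)$ such that the points $\omega y_l^{-j}$, for $0\le j\le k$, are distinct. Let $\Delta(\omega)$ be the set of these points. It meets at most $2k$ other sets $\Delta(\omega')$ with $l(\omega')=l(\omega)$. So we can assign colours $\kappa(\omega)\in\{0,\dots,2k\}$ in such a way that sets with the same index and the same colour are disjoint.

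Fix $\omega\in\Omega_0$, with index $l$ and colour $\kappa$. Since $\bar A$ contains the conjugates of $\bar E$ by $\bar y_l^j$ for $0\le j\le k$, the group $\bar E$ fixes every $\alpha\in\Delta(\omega)$. As $\bar E$ is perfect and $\mathrm{Out}(S)$ is soluble, any lift $v_{l,\kappa}$ induces an inner automorphism of $S_\alpha$. Multiplying $v_{l,\kappa}$ by elements of these factors $S_\alpha$, we make it act nontrivially on $S_\alpha$ for $\alpha=\omega y_l^{-j_0}$ and trivially for the other $\alpha\in\Delta(\omega)$. By the choice of colours, these adjustments can be made for all $\omega\in\Omega_0$ simultaneously. Among the conjugates $v_{l,\kappa}^{y_l^j}$ with $0\le j\le k$, only the one with $j=j_0$ now acts nontrivially on $S_\omega$. By Lemma \ref{u}, the element $a_{l,\kappa}$ acts on $S_\omega$ as this conjugate does. This proves (\ref{act}).

Suppose that an epimorphism $\phi:A\to T$ violates (d). It does not factor through $\bar A$, so it maps $A\cap M$ onto $T$. By Lemma \ref{five}(1), exactly one simple factor $D$ of $A\cap M$ is not contained in $\ker\phi$. Thus $D$ is normal in $A$ and is centralized by $\ker\phi$. Moreover $S\cong D\cong T$ satisfies $w$. By Lemma \ref{five}(2), the group $D$ projects onto $S_\omega$ for some $\omega\in\Omega_0$. This projection commutes with the action of $A$, so $\ker\phi$ centralizes $S_\omega$. Since $\ker\phi$ contains all the $a_{l,\kappa}$, this contradicts (\ref{act}).
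\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
Let $\bg$ be a $d$-tuple in $G$. We show that $\langle\bg\rangle N/N$ is virtually nilpotent. Replacing $G$ by the closure of $\langle\bg\rangle$, we may assume that $G$ is finitely generated.

We first choose $y_1,\dots,y_t$ and $K$. By Theorem \ref{NS}(3), the subgroup $G^{k!}$ is open, hence topologically finitely generated. So it is topologically generated by finitely many powers $y_1^{k!},\dots,y_t^{k!}$. Let $M=\prod_{\omega\in\Omega}S_\omega$ be a nonabelian chief factor of a finite continuous image of $G$. Suppose that $M$ satisfies $w$ and that, for some $\omega$, the cycle of every $y_l$ through $\omega$ has length at most $k$. Then $G^{k!}$ fixes $\omega$, so $|\Omega|\le|G:G^{k!}|$. As only finitely many nonabelian finite simple groups satisfy $w$, both $|M|$ and $|G:C_G(M)|$ are bounded independently of $M$. Hence some open normal subgroup $K$ centralizes all such factors $M$. None of them can lie inside $K$. So $K/L$ has property $(*)$ in $G/L$, for every open normal subgroup $L\le K$.

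Next we choose $X$. Let $F$ be free of rank $d$, and let $R_0$ be the intersection of the normal subgroups of finite index in $F$ that contain $w(F)$. By Theorem \ref{BM}, the group $F/R_0$ is virtually nilpotent. So is $F/R$, where
\[R=\{r\in R_0\mid r(\bg)\in K\}.\]
Let $X\subseteq R$ be the finite set given by Lemma \ref{finiteX}.

For each open normal subgroup $L\le K$, consider the set of pairs $(\bh,\bz)$ in $G$ whose image in $G/L$ is good. This set is closed, and it is nonempty by Proposition \ref{good}. Since goodness passes to quotients, these sets have the finite intersection property. By compactness there is a pair $(\bh,\bz)$ that is good modulo every such $L$. Define $b_i$ and $a_{l,\kappa}$ as before, and let $U(\bh)$, $E$ and $A$ now denote the closed subgroups with the generators given above.

By (a), the group $U(\bh)$ is finitely generated and pronilpotent. By Lemma \ref{pronil}, its image in $G/N$ lies in $\XX$. The choice of $X$ now shows that
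\begin{equation}\label{vn}
\langle\bh\rangle N/N\ \text{ is virtually nilpotent.}
\end{equation}
This group is therefore residually finite, and it satisfies $w$. So $r(\bh)\in N$ for all $r\in R_0$. Also $a_{l,\kappa}\in w(G)\le N$. Thus the finite set
\[Y=\{r(\bh)\mid r\in X^*\}\cup\{a_{l,\kappa}\mid 1\le l\le t,\ 0\le\kappa\le 2k\}\]
is contained in $N\cap A$.

By (c), the image of $b_i$ in $AL/L$ lies in $O^p(AL/L)$ for every prime $p$, hence in the derived subgroup. Since $A'$ is closed, $b_i\in A'$. By (b), the subgroups $E^{y_l^j}$ with $0\le j\le k$ lie in $A'$ as well. Hence $A'\langle Y\rangle$ is dense in $A$. So a continuous simple quotient of $A$ in which $N\cap A$ dies cannot be abelian. It cannot be nonabelian either, by (d), since it satisfies $w$. Therefore $N\cap A$ is dense in $A$.

Lemma \ref{dense} now gives $A'\le N$. Hence $h_i^{-1}g_i=b_i\in N$ for all $i$, and the theorem follows from (\ref{vn}).
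\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence of (2) and (3) is the compactness argument mentioned in the introduction, applied to the free profinite groups of finite rank. By Theorem \ref{known}(2), condition (2) implies (1).

Let $w$ be a J-word and $G$ a finitely generated profinite group. By Theorem \ref{quot}, the finitely generated subgroups of $G/w(G)$ are virtually nilpotent, hence residually finite. By Theorem \ref{BM} they satisfy the law $[x_0^e,\dots,x_c^e]$. Therefore
\[T=\gamma_{c+1}(G^e)\le w(G).\]
By Theorem \ref{NS}, the subgroup $G^e$ is open and $T$ is closed. So we may replace $G$ by the virtually nilpotent group $G/T$.

Let $\Gamma$ be a dense finitely generated abstract subgroup of $G$. It is virtually polycyclic, so $w$ has some finite width $f$ in $\Gamma$ by Roman'kov's theorem (\cite{rom}; see also \cite{words}). The set of products of $f$ elements of $G_w\cup G_w^{-1}$ is closed and contains $w(\Gamma)$, which is dense in $\overline{w(G)}$. Hence $w(G)=\overline{w(G)}$.
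\end{proof}

\begin{proof}[Proof of Corollary \ref{bfcJ}]
Let $f$ be the bound in Theorem \ref{main}(3), and let $H$ be a finite quotient of $G$. All conjugacy classes of $w(H)$ have size at most $m^f$. By Neumann's theorem, $|w(H)'|$ is $(d,m,w)$-bounded. Since $G$ is residually finite, the same bound holds for $|w(G)'|$.
\end{proof}

\section{A BFC-theorem for multilinear commutators}

In this section $G$ is an arbitrary group. In place of bounded width we use the following property. Let $X$ be a normal subset of $G$ and let $L\le\langle X\rangle$. For $0<\varepsilon\le1$, we say that $X$ is \emph{$\varepsilon$-spread over $L$} if, for every finite list of proper subgroups of $\langle X\rangle$ containing $L$, some element of $X$ lies outside a proportion at least $\varepsilon$ of them.

We need three remarks. First, if a product of $r$ elements of $X\cup X^{-1}$ lies outside a proportion $\delta$ of the list, then some element of $X$ lies outside a proportion at least $\delta/r$. Second, every group is $\frac12$-spread over $1$. Indeed, given proper subgroups $H_i$, choose $a_i\notin H_i$. A random subproduct of the $a_i$ lies outside each $H_i$ with probability at least $\frac12$, as observed by Babai, Luks and Seress \cite{bls}. Third, if $B$ is normal in $G$ and $H\le G$, then $\{g\mid[B,g]\le H\}$ is a subgroup, because $[b,gg']=[b,g][b^g,g']$.

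\begin{lemma}\label{spread}
Let $X,Y$ be normal subsets of $G$, and put $U=\langle X\rangle$, $V=\langle Y\rangle$ and $W=[U,V]$. Suppose that $X$ is $\varepsilon$-spread over $U'\cap W$ and $Y$ is $\varepsilon$-spread over $V'\cap W$. Then $Z=\{[x,y]\mid x\in X,\ y\in Y\}$ is $(\varepsilon^3/12)$-spread over $W'$.
\end{lemma}

\begin{proof}
The set $Z$ is normal and generates $W$. We may assume that $W$ is abelian. At least a third of a given list of proper subgroups $H<W$ fall under one of the three cases below, and we keep only those. Each time we choose an element, we discard the members of the list for which the choice fails.

\emph{Case 1: $[W,U]\le H$.} The subgroup $\{g\in V\mid[U,g]\le H\}$ is proper in $V$ and contains $W$. Choose $y\in Y$ outside it. The map $g\mapsto[g,y][W,U]$ is a homomorphism from $U$ to an abelian group. So $\{g\in U\mid[g,y]\in H\}$ is a proper subgroup of $U$ containing $U'$. Choose $x\in X$ outside it. Then $[x,y]\notin H$ for a proportion at least $\varepsilon^2$ of the list. By symmetry, the same conclusion holds for a list of proper subgroups containing $[W,V]$.

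\emph{Case 2: $[W,U]\not\le H$ and $[W,V,U]\le H$.} Choose $x\in X$ outside the proper subgroup $\{g\in U\mid[W,g]\le H\}$, which contains $W$. Then $\{a\in W\mid[a,x]\in H\}$ is a proper subgroup of $W$ containing $[W,V]$. By Case 1 we can choose $z\in Z$ outside it. So $z^{-1}z^x\notin H$ for a proportion at least $\varepsilon^3$.

\emph{Case 3: $[W,V,U]\not\le H$.} In the same way, choose $x\in X$ with $[[W,V],x]\not\le H$. The subgroup $H^*=\{a\in W\mid[a,x]\in H\}$ does not contain $[W,V]$, so we can choose $y\in Y$ with $[W,y]\not\le H^*$. Now $\{a\in W\mid[a,y,x]\in H\}$ is a proper subgroup of $W$. By the second remark we can choose $a\in W$ outside it. Thus $[a,y,x]\notin H$ for a proportion at least $\varepsilon^2/2$. Finally, $[a,y,x]=[(y^a)^{-1}y,x]$ is a product of two elements of $Z\cup Z^{-1}$.

In each case the first remark completes the proof.
\end{proof}

\begin{lemma}\label{spreadw}
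Let $w$ be a multilinear commutator in $n$ variables. There is $\varepsilon>0$, depending only on $n$ and $s$, such that $G_w$ is $\varepsilon$-spread over $1$ in every soluble group $G$ of derived length at most $s$.
\end{lemma}

\begin{proof}
We use induction on $n$. All constants depend only on $n$ and $s$. The case $n=1$ is the second remark. Let $w=[w_1,w_2]$ and $W=w(G)$. By induction and Lemma \ref{spread}, the set $Z_0=G_w$ is spread over $W'$. Put $Z_{j+1}=\{[z,z']\mid z,z'\in Z_j\}$. By repeated use of Lemma \ref{spread}, the generating set $Z_j$ of $W^{(j)}$ is spread over $W^{(j+1)}$ for each $j<s$.

Given a list of proper subgroups $H<W$, there is a $j<s$ such that a proportion at least $1/s$ of them contain $W^{(j+1)}$ but not $W^{(j)}$. Apply the previous paragraph to their intersections with $W^{(j)}$. Every element of $Z_j$ is a product of $2^j$ elements of $G_w\cup G_w^{-1}$, so the first remark gives the result.
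\end{proof}

\begin{proof}[Proof of Theorem \ref{bfc}]
Put $W=w(G)$. By \cite[Theorem 1.3]{dms}, the order of $[w(W),W]$ is $(m,n)$-bounded. Factoring it out, we may assume that $G$ is soluble of derived length at most $2n$, since $H^{(n-1)}\le w(H)$ for every group $H$. Let $\varepsilon$ be given by Lemma \ref{spreadw} for $s=2n$.

The subgroups $[W,b]$ with $b\in G_w$ are normal in $W$ and generate $W'$. They have $m$-bounded order by \cite[Lemma 2.2]{dms}. Suppose that $b_1,\dots,b_t\in G_w$ are such that the chain
\[N_0=1,\qquad N_j=N_{j-1}[W,b_j]\]
is strictly increasing. Each $H_j=\{a\in W\mid[a,b_j]\in N_{j-1}\}$ is a proper subgroup of $W$. So some $a\in G_w$ lies outside $H_j$ for at least $\varepsilon t$ indices $j$. For these indices $a^{-1}a^{b_j}\in N_j\setminus N_{j-1}$, and so the conjugates $a^{b_j}$ are distinct. Hence $t\le m/\varepsilon$. For a chain of maximal length we have $N_t=W'$, and therefore $|W'|$ is $(m,n)$-bounded.
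\end{proof}

\end{document}
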